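\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Vs}{\mathcal{V}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Fs}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\spec}{\mathfrak{D}}
\newcommand{\zoom}{\mathsf{Z}}
\newcommand{\rk}{\mathsf{k}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
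\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Frisch--Parisi formula for the Kraichnan passive scalar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider a passive scalar carried by the incompressible, self-similar Kraichnan velocity, in any dimension $d\geq2$ and at any roughness.
We prove the Frisch--Parisi formula: on the increasing part of the spectrum, the Hausdorff dimension of the points with a given H\"older exponent is almost surely the Legendre transform of the structure-function exponents.
We also prove Kolmogorov's refined similarity relation for the dissipation in a fluid parcel.
The proof resembles the tree decomposition of moments that Lin and Tsai introduced for the KPZ equation.
Here the branches of the tree are shrinking corridors around fluid particles.
\end{abstract}
\maketitle

\section{Introduction}\label{s.intro}
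The subject of this paper is Kraichnan's model \cite{Kra68} of turbulent transport,
\begin{align}\label{e.spde}
 \dd\theta+\circ\,\dd W\cdot\nabla\theta=0,\qquad \theta=\theta_t(x),\quad x\in\R^d,\quad d\geq2.
\end{align}
The field $W$ is centered Gaussian, Brownian in time and divergence free, and for a fixed $\xi\in(0,2)$,
\begin{align}\label{e.cov}
 \EE\big[(W_t(x)-W_t(y))^{\otimes2}\big]=2tD(x-y),\qquad
 D(z):=|z|^\xi\Big(\mathrm{Id}+\frac{\xi}{d-1}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big)\Big).
\end{align}
This is the basic model for the study of turbulent intermittency; see \cite{FGV01,Dri26} for surveys.

Parisi and Frisch \cite{PF85} proposed that intermittency has a geometric origin.
A turbulent field should have a continuum of H\"older exponents, each attained on a fractal set, and the dimensions of these sets should be Legendre dual to the scaling exponents of the moments.
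We prove this for \eqref{e.spde}.

Fix $T>0$ and a bounded, compactly supported $\theta_0$ with $\int\theta_0\neq0$.
Define the structure functions and the pointwise H\"older exponent by
\begin{align*}
 S_p(r):=\EE\int_{\R^d}\fint_{|z|\leq r}|\theta_T(x+z)-\theta_T(x)|^p\,\dd z\,\dd x,
 \qquad
 H(x):=\liminf_{r\to0}\frac{\log\osc_{B(x,r)}\theta_T}{\log r},
\end{align*}
where $\osc$ is the essential oscillation.
Let $\dim$ denote Hausdorff dimension, and write $\asymp$ when a ratio stays between two positive constants as $r\to0$.

\begin{thm}\label{t.main}
There is an increasing, strictly concave function $p\mapsto\zeta_p>0$, depending only on $(d,\xi)$, such that $S_p(r)\asymp r^{\zeta_p}$ for every $p>0$.
Set
\begin{align}\label{e.spec}
 \spec(h):=\inf_{p>0}\,(ph+d-\zeta_p),\qquad h_0:=\zeta'(0+)\in(0,\infty].
\end{align}
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item For every $h\in[0,h_0)$ with $\spec(h)>0$, almost surely
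\begin{align}\label{e.FP}
 \dim\{x:H(x)=h\}=\spec(h).
\end{align}
These $h$ form an interval of positive length, on which $\spec$ is strictly increasing.
\item Almost surely, for all $h\geq0$ at once, the set $\{H\leq h\}$ has dimension $\spec(h)$ if $\spec(h)>0$, and is empty if $\spec(h)<0$.
\item If $d\geq3$, then $h_0\leq1$ and $\spec(h_0)=d$.
\end{enumerate}
\end{thm}

The assertions about $S_p$ make the formula meaningful and nondegenerate.
The main content is the lower bound in \eqref{e.FP}.
It says that the rare events behind the averaged quantity $S_p$ occur in almost every realization of the flow, on a set of the largest possible dimension.

\subsection{Velocity, particles, solution}\label{s.model}
Put $\gamma:=2-\xi$. Length $r$ corresponds to time $r^\gamma$.
The tensor $D(z)$ is a constant multiple of $\int(1-\cos k\cdot z)(\mathrm{Id}-|k|^{-2}k\otimes k)|k|^{-d-\xi}\dd k$; see \cite{Hak03}.
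Let $\Vs$ be the Hilbert space of divergence-free fields modulo constants with squared norm $c\int|\hat b|^2|k|^{d+\xi}\dd k$, where $c$ is chosen so that
\begin{align}\label{e.reproduce}
 e\cdot(b(x)-b(x'))=\ip{b,(D(\cdot-x')-D(\cdot-x))e}_{\Vs},\qquad e\in\R^d.
\end{align}
Take an orthonormal basis $(b_k)$ of smooth compactly supported fields, a smooth radial probability density $\varphi$ supported in the unit ball, and independent Brownian motions $\beta^k$.
Set
\begin{align*}
 v_k:=b_k-\int b_k\varphi,\qquad W_t:=\sum_kv_k\beta^k_t.
\end{align*}
The density $\varphi$ only selects a moving frame.
Changing it translates $\theta_T$ by a random vector, which affects none of the results.

A \textbf{particle} is a solution of $\dd X=\sum_kv_k(X)\dd\beta^k$, in any filtration for which the $\beta^k$ are independent Brownian motions.
It need not be a function of $W$, but its conditional law given $W$ is unique (Appendix~\ref{s.app}).
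Different particles are always taken conditionally independent given $W$.
Let $K_{s,t}(x,\cdot)$ be the conditional law of $X_t$ when $X_s=x$, and let $P_{s,t}f$ be the density of $\int f(x)K_{s,t}(x,\cdot)\,\dd x$.
The solution of \eqref{e.spde} is $\theta_t:=P_{0,t}\theta_0$.
This is the Wiener chaos solution of Le Jan and Raimond \cite{LR02,LR04}.

\subsection{Refined similarity}
Define
\begin{align*}
 \epsilon_r(x):=r^{-\gamma}\fint_{B(x,r)}\big(P_{T-r^\gamma,T}(\theta_{T-r^\gamma}^2)-\theta_T^2\big).
\end{align*}
With a molecular diffusivity $\kappa$, the integrand would equal $2\kappa\int_{T-r^\gamma}^TP_{s,T}|\nabla\theta_s|^2\dd s$; compare \cite{DE17}.
Thus $\epsilon_r$ is the dissipation rate in a fluid parcel of size $r$, averaged over one turnover time.
Kolmogorov's refined similarity hypothesis \cite{Kol62} predicts its moments.

\begin{thm}\label{t.rsh}
For every $p>0$, $\EE\int\epsilon_r(x)^p\,\dd x\asymp r^{\zeta_{2p}-p\zeta_2}$, and $\zeta_2=\gamma$.
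\end{thm}

\subsection{Mechanism, corridors}
This subsection is informal.
Follow a particle $Y$, and at time $T-\ell^\gamma$ look at the scalar within distance $\ell$ of it.
As $\ell\to0$, these windows form a \textbf{corridor} in spacetime that closes at $(T,Y_T)$.
The noise in each dyadic piece of the corridor acts on the scalar by a random linear map.
A singularity forms at $Y_T$ when these maps contract less than they typically do.
Reaching scale $\ell$ with contrast $\ell^h$ has probability about $\ell^{I(h)}$, where
\begin{align*}
 I(h):=\sup_{p>0}\,(\zeta_p-ph)=d-\spec(h).
\end{align*}
Two corridors share their noise until their width drops below their distance, and are almost independent afterwards.
So the corridors form a tree with $\ell^{-d}$ branches at scale $\ell$, and about $\ell^{-\spec(h)}$ branches carry contrast $\ell^h$.

\subsection{Ingredients of the proof, tree decomposition}
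The plan has a parallel in the work of Lin and Tsai \cite{LT23} on the KPZ equation.
They turn fixed-time moment exponents into geometric information.
To do so they take a Legendre transform, cut the moments at intermediate times, and factor them over a tree of noise corridors with independent branches.

In their setting the factorization rests on positivity and on known moment exponents.
Here the increments of $\theta$ can cancel, the exponents are unknown, and the noise has long-range correlations.
Two ingredients overcome this.
Along one corridor, moments factor up to a constant (Proposition~\ref{p.mom}).
The reason is that the evolution is nearly compact and that the noise can rearrange the scalar arbitrarily.
Between corridors, correlations decay like a power of the distance (Lemma~\ref{l.weight}).
Incompressibility then supplies the count $\ell^{-d}$ of branches.

Several classical ideas also enter.
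Deducing factorization from irreducibility is modeled on the theory of matrix products \cite{Fen09}.
The tilted measure in Section~\ref{s.spec} follows Kahane and Peyri\`ere \cite{KP76}, and the moving frames go back to Belinicher and L'vov \cite{BL87}.
Viewing turbulent exponents as growth rates of a Markov process in the scale variable is familiar in physics; see \cite{MT26}.

\subsection{Beyond Theorem~\ref{t.main}}
We treat the unforced scalar and a velocity with no large-scale cutoff.
We do not compute $\zeta_p$.
We also do not treat the level sets with $h\geq h_0$, which positive moments cannot resolve, or the borderline case $\spec(h)=0$.
We expect part (c) to hold for $d=2$, but do not prove it.

\subsection{Literature}
Nonlinear exponents for \eqref{e.spde} were predicted in \cite{Kra94}.
They were computed perturbatively in \cite{CFKL95,GK95,SS95}, studied by instantons in \cite{BL98}, and measured numerically in \cite{CLMV00}; see also \cite{LCT26}.
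On the rigorous side, Hakulinen \cite{Hak03} bounded the stationary correlation functions of the self-similar model.
The closest results are those of Galeati, Grotto and Maurelli \cite{GGM24} and of Drivas, Galeati and Pappalettera \cite{DGP25}.
For velocities with a large-scale cutoff, they identify $\gamma/2$ as the sharp mean-square regularity.
This corresponds to the single value $\zeta_2$ and does not determine the singular sets.

For general functions, the Legendre transform gives at best an upper bound on the spectrum \cite{Eyi95,Jaf97}.
Equality is known for generic functions \cite{Jaf00} and in some explicit examples, including Burgers' equation with Brownian data \cite{Ber98,Jaf99} and limits of binormal flows \cite{BV22}.
We know of no earlier proof of \eqref{e.FP} for the Kraichnan scalar.

\subsection{Notation}\label{s.notation}
By scaling we take $T=1$.
We write $B_R:=B(0,R)$, use $|\cdot|_p$ for Lebesgue norms and $\norm{\cdot}_{L^p}$ for moments, and let $\Gs_t$ be the filtration of $W$.
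Constants $c,C$ may change from line to line.
A bound that contains $C_A$ holds for every $A<\infty$.

Fix $q\geq2$ and $w(x):=(1+|x|)^{-d-2q}$.
Let $\Hs$ be $L^2(w\,\dd x)$ modulo constants, with norm $\norm{\cdot}$.
When a representative is needed, we take the one with $\int fw=0$.
Dilations act boundedly and strongly continuously on $\Hs$, and
\begin{align}\label{e.wr}
 \norm{f(r\,\cdot)}^2=\inf_{c\in\R}\int|f-c|^2w_r,\qquad w_r(y):=r^{2q}(r+|y|)^{-d-2q}.
\end{align}
With $Y$ a particle started at the origin, define the random linear maps
\begin{align*}
 A_tf:=(P_{0,t}f)(Y_t+\cdot),\qquad \zoom_rf:=(A_{1-r^\gamma}f)(r\,\cdot),\quad r\in(0,1].
\end{align*}
Fix $\psi\in C_c^\infty(B_2)$ with $\int\psi=0$ and $\int_{B_1}\psi=1$.
The \textbf{contrast} of $f$ is $\alpha(f):=|\int\psi f|\leq C\norm f$.
Put $M:=2\norm{\ind_{B_1}}$, call $f\neq0$ \textbf{good} if $\norm f\leq M\alpha(f)$, and set
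\begin{align*}
 \Ks:=\{f:\alpha(f)=1,\ \norm f\leq2M\}.
\end{align*}
A subset of $\Hs$ is \textbf{admissible} if it is weakly compact and does not contain $0$. The set $\Ks$ is admissible.
A \textbf{rearrangement} is a measure-preserving bijection of $\R^d$, modulo null sets, that equals the identity outside a bounded set.

\subsection*{Outline}
Section~\ref{s.mom} treats one corridor and proves the assertions about moments.
Section~\ref{s.spec} treats the tree and proves the dimension formula.
The continuity and decorrelation estimates used in these two sections are proved in Section~\ref{s.conti}.
Appendix~\ref{s.app} establishes the basic properties of the model.

\section{Moments and large deviations along one corridor}\label{s.mom}

\subsection{Basic properties}\label{s.basic}
The following properties are proved in Appendix~\ref{s.app}.
\begin{enumerate}[label=(\Alph*),leftmargin=24pt]
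\item\label{A} The operator $P_{s,t}$ depends only on the increments of $W$ in $[s,t]$, and $P_{t,u}P_{s,t}=P_{s,u}$.
It is positive and preserves constants and integrals, so it obeys Jensen's inequality.
If $Y^y$ is a particle started at $y$ and $G\geq0$ is a $W$-measurable function on $\R^d$, then
\begin{align}\label{e.leb}
 \int G(x)\,\dd x=\int\EE[G(Y^y_t)\,|\,W]\,\dd y.
\end{align}
\item\label{B} Up to a common random translation, the joint law of the kernels and particles is invariant under shifts of space and time, and under $(t,x)\mapsto(\lambda^\gamma t,\lambda x)$.
Hence, for any particle $Y$, the functions $\theta_{1-\ell^\gamma}(Y_{1-\ell^\gamma}+\ell\,\cdot)$ form a Markov process as $\ell$ decreases.
Its transition from $\ell$ to $r\ell$ is an independent copy of $\zoom_r$.
\item\label{C} A particle $X^x$ started at $x$ satisfies $\norm{\sup_{s\leq t}|X^x_s-x|}_{L^p}\leq C_p\sqrt t\,(1+|x|)^{\xi/2}$ for $t\leq1$.
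\item\label{D} Let $\rk_t(z):=c\,t^{-d/\gamma}\exp(-|z|^\gamma/(\gamma^2t))$, normalized to have integral one. For $f,g\in L^1\cap L^2$,
\begin{align*}
 \EE\int P_{0,t}f\cdot P_{0,t}g=\iint\rk_t(x-y)f(x)g(y)\,\dd x\,\dd y.
\end{align*}
\end{enumerate}

Apply \ref{C}, and separate the cases where $|X^x_t-Y_t-x|$ is below or above $(1+|x|)/2$.
For $t\leq1$ this gives
\begin{align}\label{e.wratio}
 \norm{w(X^x_t-Y_t)/w(x)-1}_{L^p}\leq C_p\sqrt t\,(1+|x|)^{-\gamma/2},
\end{align}
and also $\EE|\psi(X_t^x-Y_t)-\psi(x)|\leq C_A\sqrt t\,(1+|x|)^{-A}$.
Set $\Lambda_t(f):=\int f(x)^2\,\EE[w(X^x_t-Y_t)\,|\,W,Y]\,\dd x$.
By the inequalities of Jensen and Minkowski,
\begin{align}\label{e.Lambda}
 \norm{A_tf}^2\leq\Lambda_t(f),\qquad
 \big\Vert\Lambda_t(f)-\norm f^2\big\Vert_{L^p}\leq C_p\sqrt t\,\norm f^2,\qquad
 \EE\Big|\int\psi\,(A_tf-f)\Big|\leq C\sqrt t\,\norm f.
\end{align}

We also need three finer facts, whose proofs are in Section~\ref{s.conti.1}.

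\begin{lem}\label{l.conti}
Let $t\in(0,1]$, $r\in(0,1)$ and $p>0$.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item If $\norm{f_n}\leq1$ and $f_n\rightharpoonup0$, then $A_tf_n\to0$ in $L^2_{\mathrm{loc}}$ in probability, and $\EE(\norm{\zoom_rf_n}-r^q)_+^p\to0$.
\item $\EE(\osc_{B_1}A_1f)^p\leq C_p\norm f^p$.
\item Let $\Ss_t(f)\subset\Hs$ be the support of the law of $A_tf$.
It is invariant under composition with rearrangements.
If $f\neq0$, its linear span is dense.
\end{enumerate}
\end{lem}

\subsection{Returning to a good state}
We begin with a deterministic observation.

\begin{lem}\label{l.level}
For admissible $\Cs$ there are $R,c_0>0$ with the following property.
For each $\eta>0$ there is $m>0$ such that every $g\in\Cs$ is within $\eta$ of constants $\lambda_\pm$ on disjoint sets $E_\pm\subset B_R$ of measure at least $m$.
Here $|\lambda_\pm|\leq1/c_0$ and $\lambda_+-\lambda_-\in[c_0,1/c_0]$.
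For $\Cs=\Ks$ one can take $R=2$.
\end{lem}
\begin{proof}
Cover $\Cs$ by finitely many sets $\{|\int\psi_ig|>1\}$, with $\psi_i\in C_c^\infty$ of mean zero.
If $B_R$ contains their supports, then $\iint_{B_R^2}|g(x)-g(y)|\geq c$ and $\int_{B_R}g^2\leq C$.
By Cauchy--Schwarz and Chebyshev, for a small $c'$ the pairs with $g(x)-g(y)\geq c'$ and $|g(x)|,|g(y)|\leq1/c'$ have measure at least $c'$.
Cut the range of values into intervals of length $\min\{\eta,c'/4\}$, and take the pair of intervals that carries the most measure.
\end{proof}

\begin{lem}\label{l.return}
For admissible $\Cs$ there is $c_0>0$ such that, for every bounded measurable $E$, every $\eta>0$ and all sufficiently small $r$,
\begin{align*}
 \inf_{f\in\Cs}\PP\big[\,\norm{\zoom_rf-\kappa\ind_E}<\eta\text{ for some }\kappa\in[c_0,1/c_0]\,\big]>0.
\end{align*}
In particular, $\inf_{f\in\Cs}\PP[\zoom_rf\text{ is good},\ \alpha(\zoom_rf)\geq c_0/2]>0$ for all small $r$.
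\end{lem}
\begin{proof}
We first find an admissible $\Cs'$ that meets $\Ss_t(f)$ for all $f\in\Cs$ and $t\in[1/2,1]$.
The dilates of $\Cs$ by a compact set of factors form an admissible set, so by \ref{B} it suffices to treat $t=1$.
For each $f\in\Cs$, Lemma~\ref{l.conti}(c) gives a mean-zero test function $\psi'$ with $\PP[|\int\psi'A_1f|>1]>0$.
This probability is weakly lower semicontinuous in $f$ by Lemma~\ref{l.conti}(a).
So finitely many $\psi_i$ satisfy $\PP[\max_i|\int\psi_iA_1f|>1]\geq c$ on $\Cs$.
By \eqref{e.Lambda}, the set $\Cs':=\{g:\max_i|\int\psi_ig|\geq1,\ \norm g\leq C\}$ works for large $C$.

Take $g\in\Cs'\cap\Ss_{1-r^\gamma}(f)$, and apply Lemma~\ref{l.level} to $\Cs'$ with a tolerance $\eta'$.
Let $B_\rho$ have measure $m$, and let $r$ be so small that $rE\subset B_\rho$.
Choose a rearrangement $\sigma$ of $B_R$ that maps $rE$ into $E_+$ and $B_\rho\setminus rE$ into $E_-$.
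With $\kappa:=\lambda_+-\lambda_-$, formula \eqref{e.wr} gives
\begin{align*}
 \norm{(g\circ\sigma)(r\,\cdot)-\kappa\ind_E}\leq C\eta'+C(\Cs',\eta')\,r^q.
\end{align*}
This is less than $\eta/2$ if first $\eta'$ and then $r$ are small, uniformly in $f$.
By Lemma~\ref{l.conti}(c), $\zoom_rf$ lies within $\eta/2$ of $\kappa\ind_E$ with positive probability.

Finally, if $f_n\rightharpoonup f$ in $\Cs$, then $\norm{\zoom_r(f_n-f)}\leq Cr^q+o(1)$ in probability, by Lemma~\ref{l.conti}(a).
Once $Cr^q<\eta/2$, the probabilities in the statement cannot tend to zero along $f_n$.
For the last assertion, take $E=B_1$ and $\eta$ small.
\end{proof}

\subsection{Factorization of the moments}\label{s.factor}
Fix $p>d/q$ and let $U(r):=\sup_{\norm f\leq1}\EE\norm{\zoom_rf}^p$.
By \ref{B} and \eqref{e.Lambda}, $U$ is submultiplicative and is bounded on compact subsets of $(0,1]$.
Hence $\zeta_p:=\lim_{r\to0}\log U(r)/\log r$ exists in $(-\infty,\infty]$, and $U(r)\geq r^{\zeta_p}$.

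Apply \eqref{e.leb}, follow the corridor down to scale $r$, and use Lemma~\ref{l.conti}(b) for the remaining time $r^\gamma$.
Since $\norm{\theta_0(y+\cdot)}\leq C(1+|y|)^{-q}$, we obtain
\begin{align}\label{e.osc}
 S_p(r/2)\leq\EE\int(\osc_{B(x,r)}\theta_1)^p\,\dd x\leq CU(r)\int\norm{\theta_0(y+\cdot)}^p\,\dd y\leq CU(r).
\end{align}
The triangle inequality gives $S_p(nr)\leq n^{\max\{p,1\}}S_p(r)$ for integers $n\geq1$.
Also $\theta_1$ is not constant, because it is integrable with nonzero integral.
Therefore
\begin{align}\label{e.apriori}
 \zeta_p\leq\max\{p,1\}<pq.
\end{align}

\begin{prop}\label{p.mom}
We have $U(r)\leq Cr^{\zeta_p}$. For every admissible $\Cs$ and all small $r$,
\begin{align}\label{e.lower}
 \inf_{f\in\Cs}\EE\big[\alpha(\zoom_rf)^p;\ \zoom_rf\text{ is good}\big]\geq c\,r^{\zeta_p}.
\end{align}
\end{prop}
\begin{proof}
Write $\zeta=\zeta_p$. Call a sequence $r_n\to0$ regular if, for some $C_0$,
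\begin{align}\label{e.regular}
 U(r_n/s)\leq C_0s^{-\zeta}U(r_n)\qquad\text{for all }n\text{ and all }s\in[r_n,1].
\end{align}

\emph{Step 1: the initial state.}
Take a regular sequence and set $\phi_n(f):=\EE\norm{\zoom_{r_n}f}^p/U(r_n)$.
We show that $\liminf_n\inf_{\Cs}\phi_n>0$.

If $f_n\rightharpoonup0$, then cutting at scale $s$ gives $\phi_n(f_n)\leq C_0s^{-\zeta}\EE\norm{\zoom_sf_n}^p$.
By Lemma~\ref{l.conti}(a), the upper limit is at most $Cs^{pq-\zeta}$.
Letting $s\to0$ and using \eqref{e.apriori}, we see that
\begin{align}\label{e.equi}
 f_n\rightharpoonup0\quad\text{implies}\quad\phi_n(f_n)\to0.
\end{align}
Note also that $\phi_n(f+g)\leq2^p(\phi_n(f)+\phi_n(g))$.

Suppose that, along a subsequence, $\phi_n(f_n)\to0$ with $f_n\in\Cs$ and $f_n\rightharpoonup f\neq0$.
Then $\phi_n(f)\to0$ by \eqref{e.equi}.
Put $\phi_n'(g):=\EE\norm{\zoom_{2r_n}g}^p/U(r_n)\leq C\norm g^p$, so that $\phi_n(g)=\EE\phi'_n(\zoom_{1/2}g)$.
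Along a further subsequence, $\phi'_n(\zoom_{1/2}f)\to0$ almost surely.
The set $\{g:\phi_n'(g)\to0\}$ is a closed linear subspace, and it contains the support of $\zoom_{1/2}f$.
By Lemma~\ref{l.conti}(c) it is all of $\Hs$.
Dominated convergence now gives $\phi_n(g)\to0$ for every $g$.
By \eqref{e.equi} and weak compactness, the convergence is uniform on the unit ball.
This is impossible, since the supremum there equals one.

\emph{Step 2: the final state.}
Suppose that $r$ is small, satisfies \eqref{e.regular}, and has $\inf_{\Cs}\EE\norm{\zoom_rf}^p\geq c_1U(r)$.
For $s\in(0,1)$, let
\begin{align}\label{e.Cs}
 \Cs_s:=\text{the weak closure of }\{g:\norm g\leq1,\ \EE\norm{\zoom_sg}^p\geq2s^{pq}\}.
\end{align}
This set is admissible by Lemma~\ref{l.conti}(a).
For $f\in\Cs$ and $g:=\zoom_{r/s}f$, cutting at scale $r/s$ gives
\begin{align*}
 c_1U(r)\leq U(s)\,\EE\big[\norm g^p;\ g/\norm g\in\Cs_s\big]+2C_0s^{pq-\zeta}\norm f^p\,U(r).
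\end{align*}
Fix $s$ so that the last term is at most $c_1U(r)/2$.
Then continue from $g$ with a step of fixed ratio $s'$, given by Lemma~\ref{l.return} for $\Cs_s$.
This shows that the left side of \eqref{e.lower}, evaluated at $rs'/s$, is at least $cU(r)$.
The numbers $s,s',c$ depend on $\Cs,c_1,C_0$ but not on $r$.

\emph{Step 3: conclusion.}
Let $u(r)$ be the left side of \eqref{e.lower} for $\Cs=\Ks$.
It is supermultiplicative, so $u(r)^n\leq u(r^n)\leq CU(r^n)$, and hence $u(r)\leq r^\zeta$.
By Steps 1 and 2, $r^{-\zeta}U(r)$ is bounded along every regular sequence.
If it were unbounded on $(0,1]$, its near-maximizers over $[1/n,1]$ would form a regular sequence along which it diverges.
So $U(r)\asymp r^\zeta$.
Every sequence is then regular, and Steps 1 and 2 give \eqref{e.lower}.
\end{proof}

\subsection{Structure functions and dissipation}\label{s.Sp}
The bound $S_p(r)\leq Cr^{\zeta_p}$ follows from \eqref{e.osc}.
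For the converse, let $\ell:=r/4$ and $\lambda:=(1+\ell^\gamma)^{1/\gamma}$.
By \ref{B}, the function $g:=\theta_1(Y^y_1+\ell\,\cdot)$ has the law of $\zoom_{\ell/\lambda}(\theta_0(y+\lambda\,\cdot))$.
For $|y|\leq1$ and small $r$, these initial states lie in one admissible set.
If $g$ is good, Lemma~\ref{l.level} gives $\iint_{B_2^2}|g(x)-g(x')|^p\geq c\,\alpha(g)^p$.
Now \eqref{e.leb} and \eqref{e.lower} yield $S_p(r)\geq cr^{\zeta_p}$.

Thus $S_p(r)\asymp r^{\zeta_p}$.
In particular $\zeta_p$ does not depend on $q$, and it is defined for all $p>0$.
It is concave by H\"older's inequality, and nondecreasing because $\theta_1$ is bounded.
It is nonnegative because the oscillation in \eqref{e.osc} is monotone in $r$.

\begin{proof}[Proof of Theorem~\ref{t.rsh}]
Let $g$ be the state at scale $r$ in the corridor of $Y^y$.
Given $g$, the variable $r^\gamma\epsilon_r(Y^y_1)$ has the law of $\fint_{B_1}V$, where $V:=A_1(g^2)-(A_1g)^2$.
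This is at most $C\Lambda_1(g)$.
As in \eqref{e.osc}, we get $\EE\int(r^\gamma\epsilon_r)^p\leq Cr^{\zeta_{2p}}$.

If $g$ is good, take $E_\pm$ from Lemma~\ref{l.level} for $g/\alpha(g)$, with $\eta=c_0/4$.
Since $V=\inf_{\lambda\in\R}A_1((g-\lambda)^2)$, we have $V\geq c\,\alpha(g)^2A_1\ind_{E_+}\,A_1\ind_{E_-}$.
By \ref{C} and \ref{D}, for a large fixed $R$ the bounded variable $\int_{B_R}A_1\ind_{E_+}A_1\ind_{E_-}$ has mean at least $c$.
Cover $B_R$ by finitely many unit balls and use \eqref{e.leb} and \eqref{e.lower}.
This gives the matching lower bound.

It remains to find $\zeta_2$.
For a general terminal time $T$, the quantity $\EE\int\epsilon_r$ converges to $-\frac{\dd}{\dd T}\EE|\theta_T|_2^2$.
By \ref{D} this derivative is finite, and it is nonzero for some $T$.
The case $p=1$ then forces $\zeta_2=\gamma$.
\end{proof}

\subsection{Strict concavity}\label{s.strict}
Suppose that $\zeta_{p'}=p'h+J$ for all $p'\in[p-\delta,p+\delta]$, where $0<\delta<p$. Necessarily $h\geq0$.
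Take $q$ with $(p-\delta)q>d$.
Let $(f_j)$ be the Markov chain with transition $\zoom_{1/2}$ and $f_0=\ind_{B_1}$, and put $N_j:=2^{jh}\norm{f_j}$.
Proposition~\ref{p.mom} gives
\begin{align}
 \EE[N_j^{p'}\,|\,f_i]&\leq C2^{-(j-i)J}N_i^{p'}&&\text{for }p'\in\{p,p\pm\delta\},\label{e.N1}\\
 \EE[N_j^p;\,f_j\text{ good}\,|\,f_i]&\geq c\,2^{-(j-i)J}N_i^p&&\text{if $f_i$ is good and $j-i$ is large.}\label{e.N2}
\end{align}
Hence there is $L$ such that the event $G_j:=\{f_j\text{ good},\ 1/L\leq N_j\leq L\}$ has probability at least $c\,2^{-jJ}$ for large $j$.

For $\lambda>1$, let $\nu$ be the first $i$ such that $f_i$ is good and $N_i\notin[1/\lambda,\lambda]$.
Apply \eqref{e.N2} at time $\nu$ and \eqref{e.N1} at time $0$, and let $j\to\infty$.
With $C$ independent of $\lambda$, this gives
\begin{align}\label{e.summable}
 \sum_i2^{iJ}\,\EE[N_i^p;\nu=i]\leq C.
\end{align}
We have $\min\{N_\nu^{p-\delta},N_\nu^{p+\delta}\}\leq\lambda^{-\delta}N_\nu^p$.
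So Markov's inequality, \eqref{e.N1} and \eqref{e.summable} give $\PP[G_j,\nu\leq j]\leq C\lambda^{-\delta}2^{-jJ}$.
Fix $\lambda$ so large that $\PP[G_j,\nu>j]\geq c\,2^{-jJ}$ for large $j$.

We claim that there are $m$ and $c'>0$ with the following property.
On $G_j$, with conditional probability at least $c'$, the state $f_{j+m}$ is good, $N_{j+m}\geq c'$, and $N_{j+m}\notin[1/\lambda,\lambda]$.
If $h>0$, this is Lemma~\ref{l.return} with $m$ large.

If $h=0$, we dilute the scalar instead.
By Lemma~\ref{l.return}, there is a dyadic $r$ such that $\zoom_r\ind_{B_1}$ falls with positive probability in an open set $\Os$ of good functions, whose norms are bounded above and away from zero.
Given $s\in(0,1)$, take sets $E_n\subset B_1$ with $\ind_{E_n}\rightharpoonup s\ind_{B_1}$.
By \ref{D}, $\zoom_r\ind_{E_n}\to s\zoom_r\ind_{B_1}$ in probability.
So for some $E=E_n$, the probability $\PP[\zoom_rf\in s\Os]$ is bounded below for $f$ near $\ind_E$.
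Precede this step by Lemma~\ref{l.return} with target $E$.
The two steps together end in a good state and multiply the norm by a factor comparable to $s$, with constants independent of $s$.
Taking $s$ small proves the claim.

The claim gives $\EE[N_{j+m}^p;\,j<\nu\leq j+m]\geq c\,2^{-jJ}$.
By \eqref{e.N1}, the terms $j<i\leq j+m$ in \eqref{e.summable} then add up to at least $c$ for every large $j$.
This contradiction proves that $\zeta$ is strictly concave. It follows that $\zeta$ is strictly increasing and positive.

\subsection{From moments to large deviations}
\begin{lem}\label{l.ldp}
Let $h<h_0$ with $I(h)<\infty$, and let $q$ be large. For every $\e>0$ and all small $r$,
\begin{align*}
 \inf_{f\in\Ks}\PP\big[\zoom_rf\text{ is good},\ \alpha(\zoom_rf)\geq r^{h+\e}\big]\geq r^{I(h)+\e}.
\end{align*}
\end{lem}
\begin{proof}
Call a pair $(h,J)$ attainable if the conclusion holds with $J$ in place of $I(h)$.
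The attainable pairs form a closed set.
The set is convex, since we can concatenate steps of ratios $r^a$ and $r^{1-a}$.

Let $\zeta$ be differentiable at $p>d/q$, with derivative $h_p$.
Use the upper bounds of Proposition~\ref{p.mom} at $p\pm\delta$, with $\delta$ small.
They show that contrasts outside $[r^{h_p+\e},r^{h_p-\e}]$ contribute $o(r^{\zeta_p})$ to \eqref{e.lower}.
So a good state with contrast in this range has probability at least $cr^{\zeta_p-ph_p+p\e}$, and $(h_p,I(h_p))$ is attainable.
Closure extends this to the one-sided derivatives and to $\zeta'(\infty)$.
Convexity fills each interval $[\zeta'(p+),\zeta'(p-)]$, on which $I$ is affine.
For large $q$, these values include the given $h$.
\end{proof}

\section{The spectrum of singularities}\label{s.spec}

\subsection{The upper bound}\label{s.upper}
Suppose $H(x)<h'$.
For infinitely many dyadic $r$, the point $x$ lies in a dyadic cube of side $r$ whose triple carries oscillation at least $r^{h'}$.
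By \eqref{e.osc} and Proposition~\ref{p.mom}, the expected number of such cubes is at most $Cr^{-(ph'+d-\zeta_p)}$.
These cubes cover $\{H<h'\}$ infinitely often.
So almost surely this set is empty if $ph'+d-\zeta_p<0$, and otherwise has dimension at most $ph'+d-\zeta_p$.
Let $p$ and $h'$ range over the rationals. Almost surely, for all $h$,
\begin{align}\label{e.upper}
 \{H\leq h\}=\emptyset\ \text{ if }\spec(h)<0,\qquad \dim\{H\leq h\}\leq\spec(h)\ \text{ otherwise}.
\end{align}

\subsection{The lower bound}\label{s.lower}
Fix $h<h_0$ with $I:=I(h)<d$, and fix $q>h+1$ large enough for Lemma~\ref{l.ldp}.
Let $\mathcal A$ be the event that $\{H\leq h\}$ carries a probability measure $\mu$ with
\begin{align*}
 \iint|x-y|^{-s}\mu(\dd x)\mu(\dd y)<\infty\qquad\text{for all }s\in[0,d-I).
\end{align*}

\begin{prop}\label{p.frost}
There is $c>0$ such that $\PP[\mathcal A]\geq c$ for every good initial condition $\theta_0\in L^1\cap L^\infty$.
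\end{prop}

The proof uses the following lemma, which takes the place of independence between branches.
It is proved in Section~\ref{s.conti.2}.

\begin{lem}\label{l.weight}
There are $C_1,\beta>0$ with the following property.
Let $r\leq1/2$ and a Borel set $\Os\subset\Hs$ satisfy $\inf_{f\in\Ks}\PP[\zoom_rf\in\Os]\geq2\pi>0$.
Then there is a weight $F\in[0,1]$, determined by $f\in\Ks$ and by the evolution relative to $Y$ during $[0,1-r^\gamma]$, such that:
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item $\EE F\geq\pi$, and $F>0$ implies $\dist(\zoom_rf,\Os)\leq C_1r^q$.
\item Let $F,F'$ be the weights of two particles started at $y,y'$, for any $f,f'\in\Ks$ centered at these points.
Then $|\mathrm{Cov}(F,F')|\leq\Gamma|y-y'|^{-\beta}$, with $\Gamma\geq1$ independent of $f,f',y,y'$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p.frost}]
\emph{Step 1: a schedule.}
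A \textbf{block} is a pair $(r,\Os)$ as in Lemma~\ref{l.weight}, together with a number $a>0$, such that every $g$ within $C_1r^q$ of $\Os$ has $\alpha(g)\geq a$ and $g/\alpha(g)\in\Ks$.
For each $k\geq1$ we choose two blocks.

The $k$th \emph{ordinary} block has $\Os=\{g\text{ good},\ \alpha(g)\geq r^{h+1/k}\}$ with $r$ small.
By Lemma~\ref{l.ldp} and $q>h+1$, we can take $a=r^{h+2/k}$ and $\pi=r^{I+2/k}$.

The $k$th \emph{marker} block creates contrast at a scale much larger than the corridor, where it will last until time $1$.
Choose a large $R_k$ such that $R_k^{-\gamma/2}\leq2^{-k}\pi$, where $\pi$ belongs to the $k$th ordinary block.
Apply Lemma~\ref{l.return} to $\Ks$ with $E:=B_1\cup(B_{2R_k}\setminus B_{R_k})$.
Note that $\norm{\ind_E-\ind_{B_1}}\leq CR_k^{-q}$ and $\alpha(\ind_E(R_k\,\cdot))=1+O(R_k^{-d})$.
Taking first $\eta$ and then $r$ small, we obtain a block in which every $g$ within $C_1r^q$ of $\Os$ also satisfies
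\begin{align}\label{e.marker}
 \alpha(g(R_k\,\cdot))\geq c_0/2,\qquad\norm{g(R_k\,\cdot)}\leq C.
\end{align}
Here $c_0$ and $C$ do not depend on $k$.

List the first marker, $n_1$ copies of the first ordinary block, the second marker, $n_2$ copies of the second ordinary block, and so on.
Let $r_n,a_n,\pi_n,\Gamma_n$ belong to the $n$th block of the list.
Put $\ell_n:=r_1\cdots r_n$ and $t_n:=1-\ell_n^\gamma$.
We take each $n_k$ so large, compared with the constants of the two blocks with index $k+1$, that
\begin{align}\label{e.schedule}
 \prod_{m\leq n}a_m\geq\ell_n^{h+o(1)},\qquad
 \prod_{m\leq n}\pi_m\geq\ell_n^{I+o(1)},\qquad
 \frac{\Gamma_{n+1}}{r_{n+1}\pi_{n+1}}=\ell_n^{-o(1)}.
\end{align}
In the same way we ensure that, when block $n$ is the $k$th marker,
\begin{align}\label{e.freeze}
 R_k=\ell_n^{-o(1)},\qquad
 \sum_{m>n}\frac1{\pi_m}\Big(\frac{\ell_{m-1}}{R_k\ell_n}\Big)^{\gamma/2}\leq C2^{-k}.
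\end{align}
In the sum, the choice of $R_k$ handles the next $n_k$ terms, and the choices of $n_k,n_{k+1},\ldots$ handle the rest.

\emph{Step 2: the tilted measure.}
There is $\delta\in(0,1/2)$, independent of the good function $\theta_0$, such that $\theta_0(y+\cdot)$ is a positive multiple of an element of $\Ks$ whenever $|y|\leq\delta$.
Start a particle $Y$ uniformly in $B_\delta$ and let $f_n:=\theta_{t_n}(Y_{t_n}+\ell_n\,\cdot)$.
Let $\Fs_n$ be generated by the noise and the particles up to time $t_n$.
Let $F_n$ be the weight of block $n$ for the state $f_{n-1}/\alpha(f_{n-1})$, and set
\begin{align*}
 M_n:=\prod_{m\leq n}\frac{F_m}{\EE[F_m\,|\,\Fs_{m-1}]}.
\end{align*}
The product is zero after the first vanishing weight.
This is a martingale of mean one.
By \eqref{e.schedule}, $M_n\leq\ell_n^{-I-o(1)}$, and $\alpha(f_n)\geq\alpha(f_0)\ell_n^{h+o(1)}$ on $\{M_n>0\}$.

Let $\PP^*$ be the law of $(W,Y)$ on $[0,1)$ that has density $M_n$ on each $\Fs_n$.
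Given the past, the evolution in block $n$ has density at most $1/\pi_n$ with respect to $\PP$.
By \ref{C}, the conditional mean of $|Y_{t_n}-Y_{t_{n-1}}|$ is at most $C\pi_n^{-1}\ell_{n-1}^{\gamma/2}(1+|Y_{t_{n-1}}|)$.
These coefficients are summable, so $Y_1:=\lim_nY_{t_n}$ exists $\PP^*$-almost surely.

\emph{Step 3: decomposition at the branching time.}
Let $(Y',M'_n)$ be a conditionally independent copy given $W$, and put $\Delta_n:=|Y_{t_n}-Y'_{t_n}|$.
We show that, uniformly in $\theta_0$,
\begin{align}\label{e.energy}
 \sup_N\EE\big[M_NM'_N(\Delta_N+\ell_N)^{-s}\big]<\infty\qquad\text{for }s\in[0,d-I).
\end{align}
Choose $\e>0$ with $d(1-\e)>I+s$.
Call $n$ \emph{close} if $\Delta_n\leq\ell_n^{1-\e}$. The index $0$ is close.

Given $W$, the density of $Y'_{t_n}$ is at most $1/|B_\delta|$, by \ref{A}.
Bounding $M'_n$ by its supremum gives $\EE[M_nM'_n;\,n\text{ close}]\leq C\ell_n^{d(1-\e)-I-o(1)}$.
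By \eqref{e.schedule}, for $N\in\{n,n+1\}$ and some $c>0$,
\begin{align}\label{e.close}
 \EE\big[M_NM_N'(\Delta_N+\ell_N)^{-s};\ n\text{ close}\big]\leq C\ell_n^{c}.
\end{align}

Now suppose that $n$ is not close, so that $L:=\Delta_n/\ell_n>\ell_n^{-\e}$.
Consider the ratio $Q:=(\Delta_n+\ell_n)^s(\Delta_{n+1}+\ell_{n+1})^{-s}$.
It never exceeds $(2L/r_{n+1})^s$.
By \ref{B} and \ref{C}, it is at most $1+CL^{-\gamma/4}$ outside an event of conditional probability $C_AL^{-A}$.
On $\{M_nM_n'>0\}$, Lemma~\ref{l.weight}(b) and \eqref{e.schedule} therefore give
\begin{align}\label{e.far}
 \EE\Big[\frac{M_{n+1}M'_{n+1}}{M_nM'_n}\,Q\,\Big|\,\Fs_n\Big]
 \leq\Big(1+\frac{\Gamma_{n+1}}{\pi_{n+1}^2L^{\beta}}\Big)(1+CL^{-\gamma/4})+\frac{C_AL^{s-A}}{\pi_{n+1}^2r_{n+1}^s}
 \leq1+C\ell_n^c.
\end{align}
Split the expectation in \eqref{e.energy} according to the last close index $n\leq N$.
Apply \eqref{e.far} backward from $N$, and then \eqref{e.close}.
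The total is at most $C\sum_n\ell_n^c\prod_m(1+C\ell_m^c)$, which proves \eqref{e.energy}.

For $s=0$, the bound says that the martingale $\bar M_n:=\EE[M_n\,|\,W]$ is bounded in $L^2$.
So under $\PP^*$ the law of $W$ has density $\bar M_\infty$, and $\PP[\bar M_\infty>0]\geq c$.
Let $\mu$ be the $\PP^*$-conditional law of $Y_1$ given $W$.
The $\PP^*$-conditional law of $Y_{t_n}$ given $\Gs_{t_n}$ is $\mu_n:=\EE[M_n\delta_{Y_{t_n}}|W]/\bar M_n$.
By dominated convergence for conditional expectations along a filtration, $\mu_n\to\mu$ weakly, $\PP^*$-almost surely.
Fatou's lemma and \eqref{e.energy} show that $\mu$ has finite $s$-energy for all $s<d-I$, almost surely on $\{\bar M_\infty>0\}$.

\emph{Step 4: the exponent at the endpoint.}
Let block $n$ be the $k$th marker. For $m\geq n$ set
\begin{align*}
 g_m:=\theta_{t_m}(Y_{t_m}+R_k\ell_n\,\cdot)/\alpha(f_{n-1}).
\end{align*}
By \eqref{e.marker}, $\alpha(g_n)\geq c_0/2$ and $\norm{g_n}\leq C$.
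Let $\delta_m$ be the $m$th term of the sum in \eqref{e.freeze}.
Under $\PP$, the function $g_m$ arises from $g_{m-1}$ through a copy of $A_t$ with $\sqrt t\leq\pi_m\delta_m$.
Hence \eqref{e.Lambda} and the density bound of Step 2 give
\begin{align*}
 \EE^*\big[\norm{g_m}^2\,\big|\,\Fs_{m-1}\big]\leq(1+C\delta_m)\norm{g_{m-1}}^2,\qquad
 \EE^*\big[|\alpha(g_m)-\alpha(g_{m-1})|\,\big|\,\Fs_{m-1}\big]\leq C\delta_m\norm{g_{m-1}}.
\end{align*}
It follows that $\PP^*[\inf_m\alpha(g_m)<c_0/4]\leq C2^{-k}$.

Particles have continuous paths, so $\theta_{t_m}\to\theta_1$ weakly, and we may let $m\to\infty$.
By the Borel--Cantelli lemma, $\PP^*$-almost surely, for all large $k$,
\begin{align*}
 \osc_{B(Y_1,2R_k\ell_n)}\theta_1\geq c\,\alpha(f_{n-1})\geq(R_k\ell_n)^{h+o(1)}.
\end{align*}
Thus $H(Y_1)\leq h$, and $\mu$ is carried by $\{H\leq h\}$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{t.main}}
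Return to the initial condition of the theorem, with $h$ and $q$ as in Section~\ref{s.lower}.
We first show that $\PP[\mathcal A]=1$.
Let $\Cs$ be the admissible set \eqref{e.Cs} for $p=2$ and $s=1/2$. Put
\begin{align*}
 \tau_n:=1-2^{-n\gamma},\qquad g_{n,x}:=\theta_{\tau_n}(x+2^{-n}\,\cdot),\qquad V_n:=\int\norm{g_{n,x}}^2\,\dd x\leq C.
\end{align*}
Say that level $n$ has a seed if $g_{n,x}/\norm{g_{n,x}}\in\Cs$ for some $x$.
If it has none, then \eqref{e.leb} and $q\geq2$ give $\EE[V_{n+1}|\Gs_{\tau_n}]\leq V_n/8$.
Start $8^nV_n$ at any level and stop it at the next seed, to get a nonnegative supermartingale.
So $8^nV_n$ is almost surely bounded on the event that only finitely many levels have seeds.

On the other hand, Plancherel's theorem gives
\begin{align*}
 4^nV_n\geq c\int_{|k|\leq1}|k|^2|\hat\theta_{\tau_n}(k)|^2\,\dd k.
\end{align*}
The right side has a positive limit, because $\hat\theta_1(0)\neq0$.
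Hence infinitely many levels have seeds.
At each such level, Lemma~\ref{l.return}, Proposition~\ref{p.frost} and \ref{B} give $\PP[\mathcal A\,|\,\Gs_{\tau_n}]\geq c$.
By L\'evy's zero--one law, $\PP[\mathcal A]=1$.

Since $h<h_0$, the infimum in \eqref{e.spec} can be restricted to $p\geq p_0$ for some $p_0>0$.
So $\spec(h')\leq\spec(h)-p_0(h-h')$ for $h'<h$.
A measure of finite $s$-energy vanishes on sets of dimension less than $s$.
By \eqref{e.upper}, $\mu$ therefore vanishes on $\{H<h\}$.
It is thus carried by $\{H=h\}$, and this set has dimension at least $\spec(h)$.
Together with \eqref{e.upper}, this proves \eqref{e.FP}.

By strict concavity, $\spec$ is finite and continuous on the nonempty interval $(\zeta'(\infty),h_0)$.
As $h\uparrow h_0$, it tends to $d-\zeta_{0+}$, which is at least $d-1$ by \eqref{e.apriori}.
It keeps that value for $h\geq h_0$.
This completes (a).

For (b), apply (a) on a countable dense subset of its interval, including the left endpoint if it belongs to the interval.
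The sets $\{H\leq h\}$ increase with $h$, so the lower bounds extend to all $h$. The upper bounds are \eqref{e.upper}.
Part (c) follows from the inequality
\begin{align}\label{e.d3}
 \zeta_p\leq p\qquad\text{for all }p>0\text{ when }d\geq3,
\end{align}
which is proved in Appendix~\ref{s.app}. \qed

\section{Continuity and decorrelation estimates}\label{s.conti}

\subsection{Proof of Lemma~\ref{l.conti}}\label{s.conti.1}
\emph{Part (a).}
Split $f_n$ into its restrictions to $B_R$ and to $B_R^c$.
The kernel $\rk_t$ defines a compact operator on $L^2(B_R)$, so \ref{D} gives $\EE|A_t(f_n\ind_{B_R})|_2^2\to0$.
For the outer part, Jensen's inequality gives
\begin{align*}
 \int|A_t(f_n\ind_{B_R^c})|^2w_r\leq\int_{B_R^c}f_n(x)^2\,\EE[w_r(X_t^x-Y_t)\,|\,W,Y]\,\dd x.
\end{align*}
As in \eqref{e.wratio}, $w_r(X^x_t-Y_t)/w(x)\to r^{2q}$ in every $L^p$ as $|x|\to\infty$.
So the right side is at most $r^{2q}$, up to an error that vanishes as $R\to\infty$, uniformly in $n$.
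If $w_r$ is replaced by the indicator of a fixed ball, the right side vanishes as $R\to\infty$.
All moments are bounded by \eqref{e.Lambda}, and both assertions follow.

\medskip\noindent\emph{Part (b).}
We first prove that, for nonnegative $f\in L^1\cap L^2$,
\begin{align}\label{e.sup}
 \big\Vert\,|P_{0,t}f|_\infty\big\Vert_{L^p}\leq C_pt^{-d/\gamma}|f|_1.
\end{align}
We use De Giorgi's iteration; a related mean-square bound is in \cite{DGP25}.
Let $|f|_1=1$ and $\lambda>0$. Put $s_i:=1-2^{-i}$ and $u_i:=|(P_{0,ts_i}f-\lambda s_i)_+|_1$.
Apply \ref{D} and the inequality $(v-\delta)_+\leq v^2/\delta$. With $\Theta:=2^{1+d/\gamma}$,
\begin{align*}
 \EE[u_{i+1}\,|\,\Gs_{ts_i}]\leq C\lambda^{-1}t^{-d/\gamma}\,\Theta^iu_i^2.
\end{align*}
If $u_i\leq(2\Theta)^{-i}$, the same bound fails at $i+1$ with conditional probability at most $C\lambda^{-1}t^{-d/\gamma}2^{-i}$.
If it never fails, then $P_{0,t}f\leq\lambda$.
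So $\PP[|P_{0,t}f|_\infty>\lambda]\leq C\lambda^{-1}t^{-d/\gamma}$.
The mass is conserved and the supremum cannot increase.
Applying the last bound on $k$ consecutive intervals of length $t/k$ therefore improves it to $C_k(\lambda t^{d/\gamma})^{-k}$.
This proves \eqref{e.sup}.

Next let $\norm f\leq1$, $R\geq1$ and $\rho_i:=R(1+2^{-i/4})$.
Classify each particle by the first $i$ such that $X_{s_i}\in B_{\rho_i}$.
Every particle that ends inside $B_R$ belongs to some class.
Start with the density $|f|$, and let $m_i$ be the total mass of class $i$, given $W$.
Clearly $m_0\leq CR^{d+q}$.

A particle of class $i\geq1$ crosses an annulus of width $cR2^{-i/4}$ in time $2^{-i}$, which by \ref{C} has probability at most $C_A2^{-iA}$.
Also, a particle from $x$ enters $B_{2R}$ with probability at most $C_A(R/(1+|x|))^A$.
Hence $\norm{m_i}_{L^p}\leq C_{A,p}R^C2^{-iA}$.
Apply \eqref{e.sup} to class $i$ on the remaining interval $[s_i,1]$, and sum over $i$.
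This bounds the $L^p$ norm of $\operatorname{ess\,sup}_{B_R}|P_{0,1}f|$ by $C_pR^C$.
Since $Y_1$ has all moments, (b) follows by decomposing over the size of $|Y_1|$ and using Cauchy--Schwarz.

\medskip\noindent\emph{Part (c).}
Let $\Phi$ be the time-one map of a smooth, compactly supported, divergence-free field $b(s,x)$, and assume $\Phi(0)=0$.
Solve $z'(s)=\int b(s,x+z(s))\varphi(x)\,\dd x$ with $z(0)=0$.
The field $\tilde b(s,x):=b(s,x+z(s))-z'(s)$ has zero $\varphi$-average, and its time-one map is $\Phi-z(1)$.
By Girsanov's theorem, adding the drift $\tau^{-1}\tilde b(s/\tau,\cdot)$ to $W$ during $[0,\tau]$ produces an equivalent law $\mathbf Q_\tau$.

Under $\mathbf Q_\tau$, Gronwall's inequality gives
\begin{align*}
 \norm{X^x_\tau-Y_\tau-\Phi(x)}_{L^p}\leq C_p\sqrt\tau\,(1+|x|)^{\xi/2}.
\end{align*}
So the maps $A_\tau$ are bounded in mean square, uniformly in $\tau\leq1$.
For $g\in C_c(\R^d)$, Jensen's inequality gives
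\begin{align*}
 \EE_{\mathbf Q_\tau}\norm{A_\tau g-g\circ\Phi^{-1}}^2
 \leq\int\EE_{\mathbf Q_\tau}\big[|g(x)-g(\Phi^{-1}(X^x_\tau-Y_\tau))|^2\,w(X^x_\tau-Y_\tau)\big]\,\dd x,
\end{align*}
which tends to zero with $\tau$. By density, the convergence holds for all $g\in\Hs$.
Moreover $A_{t-\tau}g\to A_tg$ in law, by \ref{B}.

Insert the drift at the beginning or at the end of $[0,t]$.
The law of $A_tf$ remains carried by the closed set $\Ss_t(f)$.
Letting $\tau\to0$, we obtain, for $\sigma=\Phi^{-1}$,
\begin{align}\label{e.support}
 \Ss_t(f\circ\sigma)\subset\Ss_t(f),\qquad\Ss_t(f)\circ\sigma\subset\Ss_t(f).
\end{align}

For $d\geq2$, every rearrangement is a limit in measure of time-one maps of smooth divergence-free fields supported in a fixed cube.
This is classical; see \cite{BG03}.
One approximates by a permutation of small cubes and factors it into exchanges of neighbors.
Each exchange is then realized, off a small set, by half-turns along closed streamlines.
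A further flow in a thin tube restores $\Phi(0)=0$.
This convergence implies convergence of $g\circ\sigma$ in $\Hs$, so \eqref{e.support} holds for all rearrangements.

Let $f\neq0$, and choose $\sigma$ such that the compactly supported function $g:=f\circ\sigma-f$ is nonzero.
If $\Ss_t(f)=\{0\}$, then \eqref{e.support} gives $P_{0,t}g=0$ almost surely.
This contradicts \ref{D}, because $\hat\rk_t$ is a multiple of an isotropic stable density and is therefore positive.
So $\Ss_t(f)$ contains a nonconstant function $g_0$, together with all its rearrangements.

A nonzero functional on $\Hs$ is integration against some nonconstant function $\chi$.
Choose bounded sets $E_\pm,E'_\pm$ of equal positive measure such that $g_0|_{E_+}>g_0|_{E_-}$ and $\chi|_{E'_+}>\chi|_{E'_-}$.
Take $\sigma$ that maps $E'_\pm$ onto $E_\pm$.
Exchanging $E'_+$ with $E'_-$ changes the value of $\int\chi\cdot g_0\circ\sigma$.
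So $\chi$ does not annihilate $\Ss_t(f)$, and the span is dense. \qed

\subsection{Proof of Lemma~\ref{l.weight}}\label{s.conti.2}
\emph{The weight.}
Let $t:=1-r^\gamma$ and $\rho\geq1$.
Set $u:=\ind_{B_\rho}A_tf$, and define $\Lambda$ like $\Lambda_t(f)$ but with $w\ind_{B_\rho^c}$ in place of $w$.
By \eqref{e.wr} and Jensen's inequality,
\begin{align*}
 \norm{\zoom_rf-u(r\,\cdot)}^2\leq Cr^{2q}\Lambda.
\end{align*}
By \ref{C} and \eqref{e.wratio}, $\PP[\Lambda>5M^2]\to0$ as $\rho\to\infty$, uniformly on $\Ks$.
Fix $\rho$ so that this probability is at most $\pi$.

Let $\chi$ be the continuous function that equals $1$ on $[0,1]$, equals $0$ on $[2,\infty)$, and is linear in between.
With $C_2^2:=10CM^2$, define
\begin{align*}
 F:=\chi\Big(\frac{\dist(u(r\,\cdot),\Os)}{C_2r^q}\Big)\,\chi\Big(\frac\Lambda{5M^2}\Big).
\end{align*}
Then $F=1$ when $\zoom_rf\in\Os$ and $\Lambda\leq5M^2$, and (a) holds with $C_1=3C_2$.
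The weight is a Lipschitz function of $(u,\Lambda)\in L^2(B_\rho)\times\R$.
From now on, multiplicative constants may depend on $r$ and $\rho$.

\medskip\noindent\emph{Localization.}
We may assume that $L:=|y-y'|$ is large. Let $4\rho\leq R\leq L/20$.
Pass to the moving frame $\Xi$ started at $y$, which is described in Appendix~\ref{s.app}.
In this frame the noise $W^y$ has the law of $W$, and the tagged particle starts at the origin.

Kill all particles when they leave $B_R$, and recompute $u$ and the part of $\Lambda$ that comes from $|x|\leq R/2$.
Replace the rest of $\Lambda$ by the constant $\int_{|x|>R/2}f^2w$.
Call the resulting weight $F_R$, and set $F_R=0$ if $Y$ is killed.
By \ref{C}, \eqref{e.wratio} and Jensen's inequality,
\begin{align}\label{e.localize}
 \EE|F-F_R|\leq CR^{-\gamma/2}.
\end{align}

Let $\Vs_R\subset\Vs$ be the orthogonal complement of the fields that are constant on $B_R$.
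The conditional law of a killed particle depends only on the $\Vs_R$-component of the noise (Appendix~\ref{s.app}).
The same is then true of $G:=\EE[F_R|W]$.
By martingale representation, $G-\EE G$ is a stochastic integral against $W^y$ of a predictable $\eta_s\in\Vs_R$, with $\EE\int_0^t\norm{\eta_s}_{\Vs}^2\dd s\leq1$.
Against $W$, the integrand is $\eta_s(\cdot-\Xi_s)$.
Define $\Xi',G',\eta'$ in the same way for $y'$.
By conditional independence, $\mathrm{Cov}(F_R,F'_R)=\mathrm{Cov}(G,G')$.

\medskip\noindent\emph{Near-orthogonality.}
Suppose $v\in\Vs$ is smooth on $B_{2R}$.
By the Poincar\'e lemma, $v-v(0)$ is there the divergence of an antisymmetric matrix field that depends linearly on $v$.
Cutting off this matrix field gives a compactly supported element of $\Vs$ that agrees with $v-v(0)$ on $B_R$.
Hence, for an exponent $k=k(d,\xi)$ and all $\eta\in\Vs_R$,
\begin{align}\label{e.extend}
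 |\ip{\eta,v}_{\Vs}|\leq CR^k\norm\eta_{\Vs}\,\norm{\nabla v}_{C^d(B_{2R})}.
\end{align}
Apply this to the kernel in \eqref{e.reproduce} and to its derivatives in $x$.
We find that $\eta$ is smooth outside $B_{3R}$.
Its derivatives of each positive order are at most $CR^k\norm\eta_{\Vs}|x|^{-\gamma}$ there, since at least two derivatives fall on $D$.
A second application of \eqref{e.extend} gives
\begin{align}\label{e.angle}
 |\ip{\eta,\eta'(\cdot-z)}_{\Vs}|\leq CR^{2k}L^{-\gamma}\norm\eta_{\Vs}\norm{\eta'}_{\Vs}\qquad\text{for }\eta,\eta'\in\Vs_R,\ |z|\geq L/2.
\end{align}

The martingale $\Xi-\Xi'$ has quadratic variation rate at most $C|\Xi-\Xi'|^\xi$.
So it moves a distance $L/2$ before time $t$ with probability at most $CL^{-\gamma}$.
Stop the two bounded martingales representing $G$ and $G'$ when this happens, and apply \eqref{e.angle} to their covariation.
Together with \eqref{e.localize}, this gives
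\begin{align*}
 |\mathrm{Cov}(F,F')|\leq CR^{-\gamma/2}+CR^{2k}L^{-\gamma}.
\end{align*}
Taking $R$ to be a small power of $L$ proves (b). \qed

\appendix
\section{Proof of technical tools}\label{s.app}

\begin{proof}[Particles, locality, and Properties \ref{A} and \ref{C}]
The construction follows the approach of \cite{LR02,LR04}.
The matrix $a(x):=\sum_kv_k(x)\otimes v_k(x)$ equals $2(D*\varphi)(x)$ minus a constant.
It is smooth, divergence free, and at most $C(1+|x|)^\xi$.
It is positive definite by the Fourier formula for $D$.
A particle is obtained by solving $\dd X=a(X)^{1/2}\dd B$ and completing $B$, with independent noise, to a family $(\beta^k)$.

For a step function $b$ with values in $\Vs$, let $\mathcal E(b)$ be the exponential martingale that adds the drift $b-\int b\varphi$ to $W$.
Under $\mathcal E(b)\,\dd\PP$, a particle solves the martingale problem for
\begin{align}\label{e.generator}
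 \tfrac12\nabla\cdot a\nabla+\big(b-\textstyle\int b\varphi\big)\cdot\nabla.
\end{align}
A martingale problem with continuous positive definite diffusion matrix and locally bounded drift is well posed under linear growth conditions \cite{SV79}.
The variables $\mathcal E(b)$ span a dense subspace of $L^2(W)$, even if $b$ is restricted to finite combinations of the $b_k$.
So the joint law of $(W,X)$ is unique.
Linear identities for conditional laws can then be checked on the diffusions \eqref{e.generator}.

This has three consequences.
First, the Chapman--Kolmogorov equations give the composition rule.
Second, these diffusions preserve Lebesgue measure, so $K_{s,t}$ does too.
Third, when run during $[s,t]$ and killed on leaving $B_R$, with $R\in[1,\infty]$, they depend only on the projection of $b|_{[s,t]}$ onto $\Vs_R$.
The conditional law of the killed particle therefore depends only on that component of the noise.
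This proves \ref{A} and the locality used in Section~\ref{s.conti.2}.

Since conditional laws up to time $t$ depend only on $\Gs_t$, the $\beta^k$ remain Brownian motions in the joint filtration of conditionally independent particles.
Property \ref{C} follows from the Burkholder--Davis--Gundy inequality and the bound on $a$.
\end{proof}

\begin{proof}[Moving frames and Property \ref{B}]
Let $\varphi'$ be any smooth, compactly supported probability density.
Define
\begin{align*}
 \dd\Xi_t=\int\dd W_t(\Xi_t+z)\,\varphi'(z)\,\dd z,\quad\Xi_0=y,\qquad
 \dd W^y_t(x):=\dd W_t(\Xi_t+x)-\dd\Xi_t.
\end{align*}
The equation for $\Xi$ has Lipschitz coefficients, so $\Xi$ is adapted to $W$.
Translations act orthogonally on $\Vs$.
By L\'evy's characterization, $W^y$ is the field of Section~\ref{s.model} with $\varphi'$ in place of $\varphi$.
The same construction applied to $W^y$, with $\varphi$ and $-y$, returns $W$.
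So the two fields generate the same filtration.

If $X$ is a particle for $W$, then $X-\Xi$ is a particle for $W^y$.
By uniqueness, the kernels of the two fields differ by a translation.
Taking $\varphi'=\varphi$ gives translation invariance and the frames used in Section~\ref{s.conti.2}.
Finally, $\lambda^{-1}W_{\lambda^\gamma t}(\lambda x)$ is the field built from a dilate of $\varphi$, which gives scale invariance.
\end{proof}

\begin{proof}[Proof of Property \ref{D}]
Let $Z$ be the difference of two particles started at distinct points.
It is a martingale with covariation rate $2D(Z)$.
By It\^o's formula, until $Z$ hits zero,
\begin{align*}
 \dd|Z|^\gamma=\gamma d\,\dd t+\gamma\sqrt{2|Z|^\gamma}\,\dd B.
\end{align*}
Thus $2\gamma^{-2}|Z|^\gamma$ is a squared Bessel process of dimension $2d/\gamma>2$, and it never hits zero.
Its Laplace transform \cite[Ch.~XI]{RY99} gives
\begin{align*}
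 \EE e^{-u|Z_t|^\gamma}=(1+\gamma^2ut)^{-d/\gamma}\exp\Big(-\frac{u|Z_0|^\gamma}{1+\gamma^2ut}\Big).
\end{align*}
With $u=1/(\gamma^2s)$, this reads $\EE\,\rk_s(Z_t)=\rk_{s+t}(Z_0)$.
Integrate over the starting points against $f$ and $g$, and let $s\to0$.
Dominated convergence applies because $P_{0,t}$ contracts $L^2$.
\end{proof}

\begin{proof}[Proof of \eqref{e.d3}]
Fix $\chi\in C_c^\infty$ with $\int\chi=0$ and $\int y\chi(y)\,\dd y\neq0$, and let $\chi_{x,r}:=r^{-d}\chi((\cdot-x)/r)$.
The vector $m_t:=\int y\,P_{0,t}\chi_{x,r}(y)\,\dd y$ is a martingale, with $\dd m_t=\sum_k(\int v_kP_{0,t}\chi_{x,r})\,\dd\beta^k_t$.
Its covariation rate is
\begin{align*}
 c\int|\widehat{P_{0,t}\chi_{x,r}}(k)|^2\Big(\mathrm{Id}-\frac{k\otimes k}{|k|^2}\Big)|k|^{-d-\xi}\,\dd k.
\end{align*}
The trace of this matrix is at least $d-1\geq2$ times its largest eigenvalue.
By It\^o's formula, $(\e+|m_t|^2)^{p/2}$ is a submartingale for all $\e,p>0$.
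Therefore $\EE|m_1|^p\geq|m_0|^p=cr^p$.

Taking the adjoint of \eqref{e.generator} reverses the sign of the drift.
So the adjoint of $P_{0,1}$ is the operator $P_{0,1}$ of the reversed noise $W_{1-t}-W_1$.
With $f(y):=y$, it follows that $G(x):=|\int\chi_{x,r}P_{0,1}f|$ satisfies $\EE G(x)^p\geq cr^p$ for every $x$.

The components of $f$ lie in $\Hs$, and modulo constants they are translation invariant.
For large $q$, Proposition~\ref{p.mom} and \eqref{e.Lambda} give $\EE G(Y^y_1)^{2p}\leq Cr^{\zeta_{2p}}$, uniformly in $y$.
By \eqref{e.leb}, Cauchy--Schwarz and \ref{C},
\begin{align*}
 cr^p\leq\int_{B_1}\EE G(x)^p\,\dd x\leq Cr^{\zeta_{2p}/2}\int\PP[Y^y_1\in B_1]^{1/2}\,\dd y\leq Cr^{\zeta_{2p}/2}.
\end{align*}
Hence $\zeta_{2p}\leq2p$.
\end{proof}

\end{document}
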